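\documentclass[12pt,a4paper]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[all]{xy}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem*{question*}{Question}
\theoremstyle{definition}
\newtheorem{example}[theorem]{Example}
\newtheorem{remark}[theorem]{Remark}

\newcommand{\opname}[1]{\operatorname{\mathsf{#1}}}
\renewcommand{\mod}{\opname{mod}}
\newcommand{\Mod}{\opname{Mod}}
\newcommand{\Grmod}{\opname{Grmod}}
\newcommand{\coh}{\opname{coh}}
\newcommand{\Hom}{\opname{Hom}}
\newcommand{\RHom}{\opname{RHom}}
\newcommand{\End}{\opname{End}}
\newcommand{\Ext}{\opname{Ext}}
\newcommand{\Tor}{\opname{Tor}}
\newcommand{\Tot}{\opname{Tot}}
\newcommand{\HH}{\opname{HH}}
\newcommand{\rad}{\opname{rad}}
\newcommand{\supp}{\opname{supp}}
\newcommand{\gldim}{\opname{gl.dim}}
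\newcommand{\ten}{\otimes}
\newcommand{\lten}{\otimes^{\mathbf{L}}}
\newcommand{\cb}{\mathcal{B}}
\newcommand{\cd}{\mathcal{D}}
\newcommand{\ce}{\mathcal{E}}
\newcommand{\cl}{\mathcal{L}}
\newcommand{\cm}{\mathcal{M}}
\newcommand{\co}{\mathcal{O}}
\newcommand{\PP}{\mathbb{P}}

\begin{document}

\title[Large global dimension]{Finite global dimension has no elementary bound}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
By a theorem of Schofield, the global dimension of a finite-dimensional algebra, if finite, is bounded by a function of its vector space dimension. We prove that, over every field, such a function must grow faster than any tower of exponentials of fixed height. We also prove that finiteness of the global dimension cannot be decided in elementary time. The algebras are obtained from graded algebras attached to correspondences on products of projective lines.\\
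{\bf Keywords}: global dimension, graded algebra, derived category, trivial extension, Hochschild cohomology.\\
{\bf 2020 MSC}: 16E10, 16E35, 16G10, 14F08, 68Q17.
\end{abstract}

\maketitle

\section{Introduction}

How far must one resolve the simple modules of a finite-dimensional algebra in order to be sure that its global dimension is infinite? Fix a field $k$, and let $f(d)$ be the supremum of the finite global dimensions of $k$-algebras of dimension at most $d$. Schofield~\cite{Schofield} proved that $f(d)$ is finite, by a noetherianity argument which gives no estimate. For several classes of algebras there are linear bounds. A Nakayama algebra of finite global dimension, or a quasi-hereditary algebra, with $s$ simple modules has global dimension at most $2s-2$, see~\cite{Gustafson,DR}. For a monomial algebra the dimension of the radical is a bound~\cite{IZ}. In general the number of simple modules gives no bound, as Green showed in~\cite{Green}, and Kirkman--Kuzmanovich~\cite{KK} showed that it does not help to fix the Loewy length as well. In these families, however, the dimension grows at least linearly with the global dimension.

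The size of Schofield's bound is among the open problems in the survey of Happel--Zacharia~\cite{HZ}. We know of no earlier example of an algebra whose global dimension is finite and larger than its dimension.

\begin{question*}
How fast does $f$ grow? Is $f(d)\leq d$, or is there at least a polynomial or an exponential bound?
\end{question*}

Put $\exp_0(n)=n$ and $\exp_{r+1}(n)=2^{\exp_r(n)}$. A function is \emph{elementarily bounded} if it is bounded by $\exp_r$ for some fixed $r$. Our first result shows that $f$ is not.

\begin{theorem}\label{t:main}
Let $k$ be any field. There is a constant $c$ such that for all integers $r,n\geq 1$ there is a split basic $k$-algebra $A$ of finite global dimension $g$ with the following properties.
\begin{itemize}
\item[(a)] $\dim_k A\leq c^r n$, $(\rad A)^{8r+2}=0$ and $g\geq\exp_r(n)$.
\item[(b)] The Hochschild cohomology group $\HH^g(A)$ is non-zero. Hence, if $k$ is perfect, every finite-dimensional $k$-algebra derived equivalent to $A$ has global dimension at least $g$.
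\end{itemize}
\end{theorem}

Taking $r=1$, we see that the global dimension can be exponential in the dimension already for algebras of Loewy length at most $10$. Applying the theorem with $r+1$ in place of $r$ and with $n=\lfloor d/c^{r+1}\rfloor$, we obtain
\[
f(d)\geq \exp_r(d)\qquad\text{for every $r$ and all sufficiently large $d$.}
\]
The global dimension usually varies within a derived equivalence class (see~\cite{CT} for gentle algebras). Part (b) says that in our examples it cannot be lowered by tilting.

Thus computing projective resolutions is a very slow test for finite global dimension. By our second result, every other test is slow too.

\begin{theorem}\label{t:complexity}
Let $k$ be $\mathbb{Q}$ or $\mathbb{F}_p$. No algorithm with elementarily bounded running time decides, from the structure constants of a finite-dimensional $k$-algebra, whether its global dimension is finite.
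\end{theorem}

We do not know whether the problem is decidable at all.

\medskip
Our use of graded modules resembles the method of Kalck--Yang~\cite{KY}. For a graded algebra $A$ they compute with graded modules and transport the result along the two functors
\[
\cd(A)\ \xleftarrow{\ \Tot\ }\ \cd(\Grmod A)\ \xrightarrow{\ F\ }\ \cd(\Mod FA).
\]
Here $\cd(A)$ is the derived category of dg modules, $\Tot$ takes total complexes, and $F$ forgets the grading. The auto-equivalence $\Sigma\circ\langle-1\rangle$ becomes the identity on the left and the suspension on the right. We consider $A=B\oplus M$, where $M$ is a $B$-bimodule placed in degree $1$. In a graded resolution, each application of $\Phi=?\lten_BM$ is accompanied by one application of $\Sigma\circ\langle-1\rangle$. So the same graded object records the $\Phi$-orbit of a module on the left and its projective dimension on the right. It remains to find a small bimodule for which every orbit reaches zero, but some orbit takes very long to do so. We obtain such bimodules from geometry.

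Let $X=(\PP^1_k)^m$. A \emph{program} on $X$ is a finite quiver $\Delta$ in which each arrow $\alpha$ is labelled by a closed subscheme $Z_\alpha\subseteq X\times X$. A \emph{run} of length $L$ consists of a path with consecutive arrows $\alpha_1,\ldots,\alpha_L$ and points $x_0,\ldots,x_L\in X(\bar k)$ such that $(x_{i-1},x_i)\in Z_{\alpha_i}$ for all $i$. A run may start at any vertex and any point. It is \emph{regular} if, for each $i$, there are only finitely many $y\in X(\bar k)$ with $(x_{i-1},y)\in Z_{\alpha_i}$. In Section~\ref{s:programs} we attach to $\Delta$ a finite-dimensional algebra $A(\Delta)=B\oplus M$.

\begin{theorem}\label{t:program}
Let $\Delta$ be a program.
\begin{itemize}
\item[(a)] If the lengths of the runs of $\Delta$ are bounded, then $\gldim A(\Delta)<\infty$.
\item[(b)] If $\Delta$ has a regular run of length $L$, then $\gldim A(\Delta)\geq L$.
\end{itemize}
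\end{theorem}

A program can test equations but not inequations. Moreover, (a) requires it to stop from every initial point, including generic points and points at infinity. We meet both constraints by counting with roots of unity. The inequation $z\neq1$ is certified by showing that a suitable power of $z$ has prime order, and the search for this power is timed by a smaller counter of the same kind.

The relation between the global dimension of $B\oplus M$ and the derived tensor powers of $M$ is due to Palm\'er--Roos~\cite{PR} and L\"ofwall~\cite{Lofwall}; see Minamoto--Yamaura~\cite{MY} for a treatment by graded modules. To the best of our recollection, trivial extensions are used in a similar way in recent preprints on Han's conjecture (by Liu--Shen and Kong--Liu--Shen, with bimodules coming from geometry) and on the finitistic dimension conjecture (by OpenAI). Those concern algebras of infinite global dimension, and we use no result from them. Anick~\cite{Anick} encoded computations in graded algebras. Using a counter to control a much larger one is a classical device in complexity theory~\cite{Stockmeyer,Lipton,CLLLM}.

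Section~\ref{s:trivial} contains the computation with graded modules. In Section~\ref{s:programs} we construct $A(\Delta)$ and prove Theorem~\ref{t:program}. The counters are built in Section~\ref{s:clocks}. Theorems~\ref{t:main} and~\ref{t:complexity} are proved in Sections~\ref{s:large} and~\ref{s:decide}, respectively.

\section{Trivial extensions as graded algebras}\label{s:trivial}

The results of this section are known~\cite{PR,Lofwall,MY}, and we include short proofs. Modules are right modules, $\Sigma$ is the suspension, and the degree shift $\langle-1\rangle$ moves degree $0$ to degree $1$.

Let $B$ be a finite-dimensional algebra of finite global dimension and $M$ a finite-dimensional $B$-bimodule. Let $A=B\oplus M$ be the graded algebra with $B$ in degree $0$ and $M$ in degree $1$, so that $M^2=0$. Write $\Phi$ for the endofunctor $?\lten_BM$ of $\cd^b(\mod B)$.

\subsection{The graded computation}
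We regard $B$-modules as graded $A$-modules concentrated in degree $0$.

\begin{proposition}\label{p:graded}
For $N\in\cd^b(\mod B)$ there is an isomorphism in $\cd(\Grmod B)$
\[
N\lten_AB\ \cong\ \bigoplus_{i\geq0}\,(\Sigma\circ\langle-1\rangle)^i\,\Phi^iN .
\]
\end{proposition}

\begin{proof}
Put $G(N)=N\lten_AB$. As $B$ is concentrated in degree $0$, the complex $G(N)$ is the direct sum of its homogeneous components $G(N)_i$. As $A$ is non-negatively graded, $G(N)_i=0$ for $i<0$.

We may assume that $N$ is a bounded complex of finitely generated projective $B$-modules. Applying $?\lten_AB$ to the exact sequence of complexes of graded $A$-modules
\[
0\to (\Phi N)\langle-1\rangle\to N\ten_BA\to N\to0,
\]
we get a triangle $G(\Phi N)\langle-1\rangle\to N\to G(N)\to\Sigma G(\Phi N)\langle-1\rangle$. Its first term lives in positive degrees and its second term in degree $0$. Hence $G(N)_0\cong N$, and $G(N)_i\cong\Sigma G(\Phi N)_{i-1}$ for $i\geq1$. Induction on $i$ gives $G(N)_i\cong\Sigma^i\Phi^iN$.
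\end{proof}

\subsection{Forgetting the grading}
The functor $\Tot$ sends the object in Proposition~\ref{p:graded} to $\bigoplus_i\Phi^iN$, and the functor $F$ sends it to $\bigoplus_i\Sigma^i\Phi^iN$. We write $\Phi^L=0$ if $\Phi^L$ annihilates every object.

\begin{corollary}\label{c:gldim}
If $\Phi^L=0$ for some $L$, then $\gldim A<\infty$. If $\Phi^L\neq0$, then $\gldim A\geq L$.
\end{corollary}

\begin{proof}
The algebras $A$ and $B$ have the same simple modules. Let $S$ be one of them and $P$ its minimal projective resolution over $A$. Then $P\ten_AB$ is a complex of projective $B$-modules with radical differentials, and its non-zero terms are in the same degrees as those of $P$. By Proposition~\ref{p:graded} it represents $\bigoplus_i\Sigma^i\Phi^iS$.

If $\Phi^L=0$, this object is perfect. Then $\Hom_B(P\ten_AB,B/\rad B)$ has bounded cohomology. Its differential is zero, so $P$ is bounded.

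If $\Phi^L\neq0$, we can choose $S$ with $\Phi^LS\neq0$, because the simple modules generate $\cd^b(\mod B)$. The cohomology of $\Phi^LS$ lies in non-positive degrees. So $P\ten_AB$ has non-zero cohomology in some degree $\leq-L$, and $S$ has projective dimension at least $L$.
\end{proof}

The condition $\Phi^L=0$ means that the $L$-th derived tensor power of $M$ is acyclic. It is therefore unaffected by extension of the base field.

\section{Programs and their algebras}\label{s:programs}

In this section we turn correspondences into bimodules and prove Theorem~\ref{t:program}.

\subsection{From correspondences to bimodules}\label{ss:bimodules}
Let $X=(\PP^1)^m$ and $\ce=(\co\oplus\co(1))^{\boxtimes m}$. The algebra $K=\End(\ce)$ is the $m$-th tensor power of the Kronecker algebra. It is split basic, it has dimension $4^m$ and global dimension $m$, and $(\rad K)^{m+1}=0$. The bundle $\ce$ is the external tensor power of Beilinson's tilting bundle~\cite{Beilinson}, so
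\[
\RHom(\ce,?):\cd^b(\coh X)\longrightarrow\cd^b(\mod K)
\]
is an equivalence with quasi-inverse $?\lten_K\ce$.

Let $Z\subseteq X\times X$ be a closed subscheme, with projections $\pi_1,\pi_2:Z\to X$. By Serre vanishing there is a line bundle $\cl$ on $Z$ such that
\begin{equation}\label{e:vanishing}
\Ext^i_Z(\pi_2^*\ce,\pi_1^*\ce\ten\cl)=0\qquad\text{for all }i>0.
\end{equation}
Choose one, and put
\[
M_Z=\Hom_Z(\pi_2^*\ce,\pi_1^*\ce\ten\cl),\qquad
\Psi_Z=\mathbf{R}\pi_{2*}(\mathbf{L}\pi_1^*(?)\ten\cl).
\]
Then $M_Z$ is a finite-dimensional $K$-bimodule, with left action through $\pi_1^*$ and right action through $\pi_2^*$. As $X$ is smooth and $Z$ is proper, $\Psi_Z$ preserves $\cd^b(\coh X)$. These constructions commute with extension of the base field.

\begin{lemma}\label{l:dictionary}
For $N\in\cd^b(\mod K)$ we have
$\RHom(\ce,\Psi_Z(N\lten_K\ce))\cong N\lten_KM_Z$.
\end{lemma}

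\begin{proof}
Represent $N$ by a bounded complex of finitely generated projective modules. By adjunction the left hand side is $\RHom_Z(\pi_2^*\ce,N\ten_K\pi_1^*\ce\ten\cl)$. By~\eqref{e:vanishing} this is computed by applying $\Hom_Z(\pi_2^*\ce,?)$ to each term, which gives $N\ten_KM_Z$.
\end{proof}

\begin{lemma}\label{l:support}
Assume that $k$ is algebraically closed, and let $W\in\cd^b(\coh X)$.
\begin{itemize}
\item[(a)] For each closed point $y\in\supp\Psi_ZW$ there is a closed point $x\in\supp W$ with $(x,y)\in Z$.
\item[(b)] Suppose that $\supp W=\{x\}$, that $\pi_1^{-1}(x)$ is finite, and that $(x,y)\in Z$. Then $\Psi_ZW$ has a direct summand whose support is $\{y\}$.
\end{itemize}
\end{lemma}

\begin{proof}
The complex $W$ is perfect, and so is $W'=\mathbf{L}\pi_1^*W\ten\cl$. By Nakayama's lemma, the support of a perfect complex is the set of points at which its derived fibre is non-zero. Hence $\supp W'=\pi_1^{-1}(\supp W)$.

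(a) The complex $\mathbf{R}\pi_{2*}W'$ vanishes outside the closed set $\pi_2(\supp W')$.

(b) Here $\supp W'$ is finite. So $W'$ is a direct sum of complexes supported at single points, and the summand at $(x,y)$ is non-zero. On sheaves with finite support, $\pi_{2*}$ is faithful and its higher derived functors vanish. So the direct image of this summand is non-zero and is supported at $y$.
\end{proof}

\subsection{The algebra of a program}
Let $\Delta$ be a program on $X$, with vertex set $\Delta_0$ and arrow set $\Delta_1$. Choose a line bundle satisfying~\eqref{e:vanishing} for each label, and put
\[
B=\prod_{a\in\Delta_0}K,\qquad M=\bigoplus_{\alpha\in\Delta_1}M_{Z_\alpha},\qquad A(\Delta)=B\oplus M .
\]
For an arrow $\alpha:a\to b$, the algebra $B$ acts on $M_{Z_\alpha}$ from the left through the factor $a$ and from the right through the factor $b$. Theorem~\ref{t:program} holds for every choice of the line bundles.

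\begin{proof}[Proof of Theorem~\ref{t:program}]
By Corollary~\ref{c:gldim} it suffices to show that $\Phi^L=0$ if there is no run of length $L$, and that $\Phi^L\neq0$ if there is a regular one. For this we may assume that $k=\bar k$. The category $\cd^b(\mod B)$ is a product of copies of $\cd^b(\coh X)$, one for each vertex. By Lemma~\ref{l:dictionary}, $\Phi^L$ sends an object $W$ placed at the vertex $a$ to the direct sum of the objects
\begin{equation}\label{e:composite}
\Psi_{Z_{\alpha_L}}\cdots\Psi_{Z_{\alpha_1}}W .
\end{equation}
Here the sum is over the paths $\alpha_1,\ldots,\alpha_L$ starting at $a$, and each summand is placed at the end of its path.

By Lemma~\ref{l:support}(a), every closed point in the support of~\eqref{e:composite} is the last point of a run of length $L$. If there is no such run, then $\Phi^L=0$.

Given a regular run $x_0,\ldots,x_L$ along $\alpha_1,\ldots,\alpha_L$, take $W=\co_{x_0}$. By Lemma~\ref{l:support}(b) and induction on $L$, the object~\eqref{e:composite} has a direct summand with support $\{x_L\}$. So $\Phi^L\neq0$.
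\end{proof}

\begin{example}
If $m=0$ and all labels are non-empty, then $A(\Delta)$ is the path algebra of $\Delta$ modulo the paths of length two. For an oriented cycle this is the underlying algebra of $\Gamma'(q,r)$ in~\cite{KY}.

Now let $m=1$, and let $x_0,\ldots,x_L$ be distinct rational points of $\PP^1$. Take one vertex and one loop, labelled by $\{(x_0,x_1),\ldots,(x_{L-1},x_L)\}$. Then $A(\Delta)$ has two simple modules, Loewy length at most $4$, dimension $4L+4$ and finite global dimension at least $L$. This is the phenomenon found in~\cite{KK}. The dimension is large because the points of the run are listed one by one.
\end{example}

\subsection{The size of the algebra}\label{ss:size}
From now on let $Y=(\PP^1)^4$ and $X=Y^r$. We call a closed subscheme of $Y\times Y$ an \emph{instruction}.

\begin{lemma}\label{l:size}
Let $I$ be a finite set of instructions. There is a constant $c_0\geq1$ with the following property. If every label of a program $\Delta$ on $Y^r$ is a product of $r$ members of $I$, then the line bundles can be chosen so that
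\[
\dim_kA(\Delta)\leq(|\Delta_0|+|\Delta_1|)\,c_0^r .
\]
Moreover, $A(\Delta)$ is split basic and $(\rad A(\Delta))^{8r+2}=0$.
\end{lemma}

\begin{proof}
For each $Z\in I$ fix a line bundle satisfying~\eqref{e:vanishing} on $Y$, and let $c_0$ be the maximum of $4^4$ and the numbers $\dim_kM_Z$. On a product $Z_1\times\cdots\times Z_r$ use the external product of these line bundles. By the K\"unneth formula~\eqref{e:vanishing} holds, and the resulting bimodule is $M_{Z_1}\ten_k\cdots\ten_kM_{Z_r}$. This gives the bound on the dimension. The last statement follows from $\rad A(\Delta)=\rad B\oplus M$, $M^2=0$ and $(\rad B)^{4r+1}=0$.
\end{proof}

\section{Clocks}\label{s:clocks}

In this section we construct small programs with very long runs, in which the lengths of all runs are nevertheless bounded. Put $\ell=2$ if $\operatorname{char}k\neq2$, and $\ell=3$ if $\operatorname{char}k=2$. The \emph{order} of a point of $\bar k^\times\subset\PP^1(\bar k)$ is its multiplicative order. The points of order $\ell$ form the closed subscheme defined by $1+x+\cdots+x^{\ell-1}=0$.

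\subsection{The construction}
Write $(t,z,u,v)$ and $(t',z',u',v')$ for the coordinates on the two factors of $Y\times Y$. We use the diagonal and the five instructions below. A coordinate whose new value is not mentioned is left unchanged.
\[
\begin{array}{ll}
\mathsf{reset}: & z'=1,\\
\mathsf{step}: & z'=tz,\quad u'=t,\quad v'=z',\\
\mathsf{pow}: & u'=u^\ell,\\
\mathsf{pow}^+: & u'=u^\ell,\quad v'=v^\ell,\\
\mathsf{test}: & \text{$u$ and $v$ have order $\ell$}.
\end{array}
\]
Thus $\mathsf{test}$ is a closed subscheme of the diagonal. The equation $z'=tz$ stands for its trihomogeneous form, which defines a hypersurface in $(\PP^1)^3$. If $t\neq0,\infty$, it determines $z'$ uniquely. Note that no instruction changes $t$.

The coordinates on the $j$-th factor of $Y^r$ are denoted by $t_j,z_j,u_j,v_j$. A label such as $\mathsf{step}_j\,\mathsf{reset}_{j-1}$ means the product of the named instructions in the indicated factors and of the diagonal in all other factors.

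Fix $n\geq1$. We define programs $C_1,\ldots,C_r$ on $Y^r$. The program $C_j$ acts only on the first $j$ factors, and its quiver has a distinguished source $p_j$ and a distinguished sink $q_j$. The program $C_1$ is
\[
p_1\xrightarrow{\ \mathsf{step}_1\ }\bullet\rightrightarrows\bullet\rightrightarrows\cdots\rightrightarrows\bullet\xrightarrow{\ \mathsf{test}_1\ }q_1 ,
\]
with $n-1$ pairs of parallel arrows, the two arrows of each pair being labelled by $\mathsf{pow}_1$ and $\mathsf{pow}^+_1$. For $j\geq2$, the program $C_j$ is obtained from $C_{j-1}$ by adding two vertices and four arrows:
\[
\xymatrix@C=6pc@R=3pc{
p_j\ar[r]^-{\mathsf{step}_j\,\mathsf{reset}_{j-1}} & q_{j-1}\ar[r]^-{\mathsf{test}_j}\ar@/_1pc/[d]_{\mathsf{pow}_j,\ \mathsf{pow}^+_j} & q_j\\
& p_{j-1}\ar@{-->}@/_1pc/[u]_{C_{j-1}} &
}
\]
The dashed arrow stands for the whole of $C_{j-1}$. The arrow from $q_{j-1}$ to $p_{j-1}$ stands for two arrows, which we call the \emph{return arrows}. So $C_r$ has $n+2r$ vertices and $2n+4r-4$ arrows.

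A \emph{tick} of $C_j$ is a run from $p_j$ to $q_j$. A \emph{chain} of ticks of $C_j$ is a sequence of ticks, each of which begins with the values of $t_j$ and $z_j$ with which its predecessor ends.

\subsection{All runs are bounded}

\begin{lemma}\label{l:tick}
Consider a tick of $C_j$ of length $L$. Let $t$ be the value of $t_j$, and let $z$ and $z'$ be the initial and final values of $z_j$. Then $t$ is a root of unity of order at most $\ell^L$, and
\[
z'=tz\in\langle t\rangle\setminus\{1\}.
\]
\end{lemma}

\begin{proof}
Apart from the diagonal, the instructions applied to the $j$-th factor are, in this order: $\mathsf{step}$, some number $a<L$ of instructions $\mathsf{pow}$ or $\mathsf{pow}^+$, and $\mathsf{test}$. Let $b\leq a$ be the number of occurrences of $\mathsf{pow}^+$. At the time of the test, $u_j=t^{\ell^a}$ and $v_j=(z')^{\ell^b}$. Hence $t$ has order $\ell^{a+1}$ and $z'$ has order $\ell^{b+1}$. In particular $z'\neq1$. Moreover, $z'$ is an $\ell^{a+1}$-th root of unity, and $t$ generates the group of these. Finally, $z'=tz$ because $t\neq0,\infty$.
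\end{proof}

\begin{proposition}\label{p:bounded}
For each $j$ the following hold.
\begin{itemize}
\item[(a)] The lengths of the runs of $C_j$ are bounded.
\item[(b)] The number of ticks in a chain of ticks of $C_j$ is bounded.
\end{itemize}
\end{proposition}

\begin{proof}
We first deduce (b) from (a). Suppose that all runs of $C_j$ have length at most $L$. Along a non-empty chain, $t_j$ has a constant value $t$, of order at most $\ell^L$ by Lemma~\ref{l:tick}. The values of $z_j$ after the ticks are consecutive powers of $t$, and none of them is $1$. So the chain has fewer than $\ell^L$ ticks.

We prove (a) by induction. The quiver of $C_1$ has no oriented cycle. Let $j\geq2$, and consider a run of $C_j$. The arrow leaving $p_j$ can only be its first arrow, and the arrow entering $q_j$ can only be its last. Remove these if they occur, and cut the remaining run at the return arrows. The pieces are runs of $C_{j-1}$, so their lengths are bounded. Every piece except possibly the first and the last is a tick of $C_{j-1}$. These ticks form a chain, since the return arrows do not act on the factor $j-1$. By (b) for $j-1$, the number of pieces is bounded.
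\end{proof}

\subsection{Some runs are long}
Put $N_0=n$ and $N_j=\ell^{N_{j-1}}$, so that $N_j\geq\exp_j(n)$. A point of $Y^r(\bar k)$ is \emph{calibrated} if $t_j$ has order $N_j$ for every $j$. Such points exist, because $\ell\neq\operatorname{char}k$. A run which starts at a calibrated point passes through calibrated points only. It is regular, since at a calibrated point each of our labels allows at most one successor.

\begin{proposition}\label{p:long}
Let $x$ be a calibrated point at which $z_j=t_j^i$, where $0\leq i\leq N_j-2$. Then there is a tick of $C_j$ which starts at $x$. It ends at a calibrated point at which $z_j=t_j^{i+1}$.
\end{proposition}

\begin{proof}
Put $a=N_{j-1}-1$. After the first arrow, $u_j=t_j$ has order $\ell^{a+1}$. Also $v_j=z_j=t_j^{i+1}$ is different from $1$, so it has order $\ell^{b+1}$ for some $b$ with $0\leq b\leq a$. The final test is passed if we apply $\mathsf{pow}^+_j$ exactly $b$ times and $\mathsf{pow}_j$ exactly $a-b$ times.

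For $j=1$ this is possible because $a=n-1$. For $j\geq2$, each of these $a$ return arrows has to be followed by a tick of $C_{j-1}$. The first arrow has set $z_{j-1}=1$. So these ticks have to start at points where $z_{j-1}$ is $t_{j-1}^0,\ldots,t_{j-1}^{a-1}$, respectively. Since $a-1=N_{j-1}-2$, they exist by induction.
\end{proof}

\section{Algebras of large global dimension}\label{s:large}

In this section we prove Theorem~\ref{t:main}.

\subsection{Hochschild cohomology}
The next lemma makes the global dimension visible in a derived invariant. We close the longest resolution up to a cycle by adding one arrow, and we use a grading to isolate the contribution of this arrow. The construction is suggested by the one-cycle algebras of~\cite[Section 9]{KY}.

\begin{lemma}\label{l:hochschild}
Let $A$ be a split basic algebra of finite global dimension $g\geq1$. There is a split basic algebra $A'$ with the same Loewy length such that
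\[
\dim_kA'=\dim_kA+5,\qquad\gldim A'=g+2,\qquad\HH^{g+2}(A')\neq0 .
\]
\end{lemma}

\begin{proof}
Write $A=E\oplus J$, where $J=\rad A$ and $E$ is spanned by a complete set of primitive orthogonal idempotents. The reduced bar complex $\cb=\bigoplus_{i\geq0}J^{\ten_Ei}$ computes $\Tor^A(E,E)$, so its top non-zero homology is in degree $g$. Choose primitive idempotents $e,e'\in E$ with $H_g(e\cb e')\neq0$.

Let $A'=E'\oplus J'$ be obtained from $A$ by adding two vertices, with idempotents $e_0$ and $e_\infty$, and three arrows
\[
\alpha=e_0\alpha e,\qquad\beta=e'\beta e_\infty,\qquad\gamma=e_0\gamma e_\infty .
\]
We declare that each of them annihilates $J'=J\oplus k\alpha\oplus k\beta\oplus k\gamma$ on both sides. The reduced bar complex of $A'$ is the direct sum of the subcomplexes
\[
ke_0,\quad ke_\infty,\quad k\gamma,\quad\cb,\quad\alpha\ten e\cb,\quad\cb e'\ten\beta,\quad\alpha\ten e\cb e'\ten\beta .
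\]
The last one has non-zero homology in degree $g+2$, and none has homology in a higher degree. So $\gldim A'=g+2$.

Hochschild cohomology is computed by the complex of $E'$-bimodule maps $(J')^{\ten_{E'}i}\to A'$. Grade $A'$ by placing $\gamma$ in degree $1$ and $A,e_0,e_\infty,\alpha,\beta$ in degree $0$. The cochains which raise this degree by $1$ form a direct summand of the complex. They are the linear maps $\alpha\ten e\cb e'\ten\beta\to k\gamma$. On such a cochain the two outer terms of the Hochschild differential vanish, since $J'\gamma=0=\gamma J'$. So this summand is, up to signs, the dual complex of $\alpha\ten e\cb e'\ten\beta$. It has non-zero cohomology in degree $g+2$.
\end{proof}

\subsection{The examples}

\begin{proof}[Proof of Theorem~\ref{t:main}]
Let $\Delta$ be obtained from $C_r$ by adding an arrow $q_r\to p_r$ labelled by the diagonal. Cut a run of $\Delta$ at the occurrences of the new arrow. The pieces are runs of $C_r$, and all except possibly the first and the last form a chain of ticks. By Proposition~\ref{p:bounded}, the lengths of the runs of $\Delta$ are bounded.

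Now start at $p_r$ with a calibrated point at which $z_r=1$. By Proposition~\ref{p:long} we can perform $N_r-1$ ticks, each followed by the new arrow. This is a regular run of length at least $2(N_r-1)\geq N_r$. Theorem~\ref{t:program} gives
\[
\exp_r(n)\leq N_r\leq\gldim A(\Delta)<\infty .
\]

Choose the line bundles as in Lemma~\ref{l:size}, for the six instructions of Section~\ref{s:clocks}. The constant $c_0$ does not depend on $r$ or $n$. Let $A$ be the algebra obtained from $A(\Delta)$ by Lemma~\ref{l:hochschild}. Then $(\rad A)^{8r+2}=0$ and
\[
\dim_kA\leq(3n+6r)\,c_0^r+5\leq(14c_0)^r\,n .
\]
This proves (a) and the first statement of (b). Hochschild cohomology is invariant under $k$-linear derived equivalence~\cite{Rickard}. Over a perfect field, the projective dimension of a finite-dimensional algebra as a bimodule equals its global dimension~\cite{Eilenberg}, so Hochschild cohomology vanishes above the global dimension. The second statement of (b) follows.
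\end{proof}

\begin{remark}
If $k$ is infinite, the number of simple modules can be made independent of $n$. Assign distinct rational points $y_a\in\PP^1$ to the vertices $a$ of $\Delta$. Consider the program on $\PP^1\times Y^r$ which has one vertex and, for each arrow $\alpha:a\to b$ of $\Delta$, a loop labelled by $\{(y_a,y_b)\}\times Z_\alpha$. Its runs of positive length correspond to those of $\Delta$, and regular runs correspond to regular runs. Its algebra has $2^{4r+1}$ simple modules, Loewy length at most $8r+4$, dimension at most $4\dim_kA(\Delta)$, and finite global dimension at least $\exp_r(n)$.
\end{remark}

\section{Deciding finiteness of the global dimension}\label{s:decide}

In this section we use the clocks to time the computation of a counter machine, and we deduce Theorem~\ref{t:complexity}.

\subsection{Counter machines}
A \emph{two-counter machine} $\cm$ has finitely many states, among them an initial state $s_0$ and a halting state $s_\infty$. It has two counters with values in the non-negative integers, both initially zero. Each state $s\neq s_\infty$ carries one command, of one of the following forms:
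\begin{itemize}
\item[(i)] increase counter $i$ and go to $s'$;
\item[(ii)] if counter $i$ is zero go to $s'$, and otherwise decrease it and go to $s''$.
\end{itemize}

We simulate $\cm$ on a further copy of $Y$, whose coordinates we call $(y_1,y_2,u,v)$. The value $a$ of counter $i$ is represented by the condition that $y_i$ has order $\ell^{a+1}$. Besides $\mathsf{pow}$ we use the following instructions, for $i=1,2$.
\[
\begin{array}{ll}
\mathsf{init}: & \text{$y_1'$ and $y_2'$ have order $\ell$},\\
\mathsf{inc}^i: & (y_i')^\ell=y_i,\\
\mathsf{dec}^i: & y_i'=u'=y_i^\ell,\\
\mathsf{zero}^i: & \text{$y_i$ has order $\ell$},\\
\mathsf{check}: & \text{$u$ has order $\ell$}.
\end{array}
\]
The last two are closed subschemes of the diagonal. Each of these instructions allows only finitely many successors at every point.

We define a program $P$ on $Y$. Its vertices are the states of $\cm$, a vertex $\sigma$, and a vertex $\hat s$ for each state $s$ of type (ii). There is an arrow $\sigma\to s_0$ labelled by $\mathsf{init}$. A command of type (i) gives an arrow $s\to s'$ labelled by $\mathsf{inc}^i$. A command of type (ii) gives arrows
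\[
s\xrightarrow{\ \mathsf{zero}^i\ }s',\qquad s\xrightarrow{\ \mathsf{dec}^i\ }\hat s\xrightarrow{\ \mathsf{check}\ }s''
\]
and a loop at $\hat s$ labelled by $\mathsf{pow}$.

\begin{lemma}\label{l:machine}
If $P$ has a run from $\sigma$ to $s_\infty$, then $\cm$ halts. If $\cm$ halts after $T$ steps, then $P$ has a run from $\sigma$ to $s_\infty$ of length at most $T^2+1$, starting at any given point.
\end{lemma}

\begin{proof}
After $\mathsf{init}$ both counters have the value zero. Every $\ell$-th root of an element of order $\ell^{a+1}$ has order $\ell^{a+2}$, so $\mathsf{inc}^i$ increases counter $i$. Consider a state of type (ii), and let $a$ be the value of counter $i$.

If $a=0$, the arrow $\mathsf{zero}^i$ can be taken. The arrow $\mathsf{dec}^i$ sets $u=1$, after which the run can never leave $\hat s$.

If $a\geq1$, the arrow $\mathsf{zero}^i$ cannot be taken. The arrow $\mathsf{dec}^i$ decreases the counter and gives $u$ the order $\ell^a$. The run can then pass to $s''$ after exactly $a-1$ loops, using $a+1$ arrows in all.

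Hence a run from $\sigma$ follows the computation of $\cm$ for as long as it visits states of $\cm$, and every step of the computation can be followed. Before each of the first $T$ steps the counters are smaller than $T$, so each of these steps needs at most $T$ arrows.
\end{proof}

\subsection{Timed computations}
Let $C_r$ be the clock with $n=1$. We define a program $\Delta(\cm,r)$ on $Y\times Y^r$, in which $P$ acts on $Y$ and the clock acts on $Y^r$. Replace each arrow $a\to b$ of $P$ by a new copy of $C_r$, together with an arrow $a\to p_r$ carrying the old label and an arrow $q_r\to b$ labelled by the diagonal. Then add a \emph{restart arrow} $s_\infty\to\sigma$ labelled by $\mathsf{reset}_r$. Let $A(\cm,r)$ be the algebra of this program, with line bundles chosen as in Lemma~\ref{l:size}.

\begin{proposition}\label{p:timed}
\begin{itemize}
\item[(a)] If $\cm$ does not halt, then $\gldim A(\cm,r)<\infty$.
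\item[(b)] If $\cm$ halts after $T$ steps and $T^2+2\leq\exp_r(1)$, then $\gldim A(\cm,r)=\infty$.
\end{itemize}
\end{proposition}

\begin{proof}
(a) Between two uses of the restart arrow, a run would contain a run of $P$ from $\sigma$ to $s_\infty$. By Lemma~\ref{l:machine}, the restart arrow is therefore used at most once. A run which avoids it consists of runs in copies of $C_r$, separated by pairs of arrows which do not act on $Y^r$, with at most two further arrows at each end. Except possibly for the first and the last, these runs form a chain of ticks. By Proposition~\ref{p:bounded} the lengths of all runs are bounded, and Theorem~\ref{t:program}(a) applies.

(b) Start at $\sigma$ with a point whose component in $Y^r$ is calibrated and has $z_r=1$. By Proposition~\ref{p:long}, we can perform $N_r-1\geq T^2+1$ ticks in succession. By Lemma~\ref{l:machine}, this is enough to reach $s_\infty$. The restart arrow returns to $\sigma$ with a calibrated point and $z_r=1$, so we can repeat this as often as we like. The resulting runs are regular, and Theorem~\ref{t:program}(b) applies.
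\end{proof}

\begin{proof}[Proof of Theorem~\ref{t:complexity}]
Fix a standard numbering of Turing machines in which every machine has infinitely many indices. Let $H$ be the set of integers $x\geq 0$ such that the $x$-th machine, on input $x$, answers `no' within $\exp_x(1)$ steps. No machine decides $H$ in elementarily bounded time. Indeed, for a sufficiently large index $x$ of such a machine, we would have $x\in H$ if and only if $x\notin H$.

There is a Turing machine which halts on input $x$ if and only if $x\in H$, and which then does so in a time elementarily bounded in $\exp_x(1)$. Minsky's simulation of Turing machines by two-counter machines~\cite[Chapter 14]{Minsky} has an elementarily bounded slowdown. Building the input into the machine, we obtain a constant $h$ and two-counter machines $\cm_x$, computable from $x$ in elementarily bounded time, with the following property: $\cm_x$ halts within $\exp_{x+h}(1)$ steps if $x\in H$, and it does not halt otherwise.

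Put $r=x+h+2$. Since $T^2+2\leq\exp_2(T)$ for all $T\geq0$, Proposition~\ref{p:timed} shows that
\[
x\in H\iff\gldim A(\cm_x,r)=\infty .
\]
By the proof of Lemma~\ref{l:size}, this algebra is assembled from tensor products of $r+1$ factors. The factors are taken from a fixed finite list, consisting of the algebra $K$ for $Y$ and of one bimodule for each instruction. So its structure constants can be computed from $x$ in elementarily bounded time. An algorithm as in the theorem would therefore decide $H$ in elementarily bounded time, which is impossible.
\end{proof}

Theorem~\ref{t:program} alone cannot give undecidability. For a program on $X$, the starting points of the runs of length $L$ form a closed subset $X_L$ of $\Delta_0\times X$. These subsets can be computed by elimination. They decrease, and $X_L$ determines $X_{L+1}$, so the sequence is constant as soon as two consecutive terms agree. By noetherianity this happens eventually. Hence one can decide whether the runs of a given program are bounded. For arbitrary algebras the following remains open.

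\begin{question*}
Is Schofield's function $f$ bounded by a computable function?
\end{question*}

\end{document}
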